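# Critical and subcritical moments of the Erdős–Hooley Delta-function

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the moment of order $t\ge1$ of the Erdős–Hooley function, with a multiplicative weight of mean $z$ on the primes, when $z\le t/(2^t-1)$. We show that a transition takes place at $z=1/\log 3$. Below this value we obtain an asymptotic formula, including on the critical curve $z=t/(2^t-1)$. At the transition we find the exact order, which involves a power of $\log\log\log x$. The order of magnitude is thereby determined for every $z>0$ once $t\ge1.25$.

**Keywords:** concentration of divisors, Erdős–Hooley function, weighted moments, random subset sums.

## 1. Introduction

The function
$$\Delta(n):=\max_{u\in\mathbb R}\big|\{d:\ d\mid n,\ e^u<d\le e^{u+1}\}\big|$$
measures how closely the divisors of $n$ can cluster. Its averages have been studied since Hooley's paper [9]; see [8] for the classical theory. Write $\log_k$ for the $k$-th iterate of the logarithm. Following the work of Koukoulopoulos and Tao [11], it is known that
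$$x(\log_2x)^{1.3533}\ll\sum_{n\le x}\Delta(n)\ll x(\log_2x)^{5/2}.$$
The lower bound is due to Ford, Koukoulopoulos and Tao [7], and the upper bound to La Bretèche and Tenenbaum [2].

For $z>0$, let $\mathcal M_z$ be the set of multiplicative functions $\varrho\ge0$, bounded on prime powers, such that for some $c>0$
$$\sum_{p\le y}\varrho(p)\log p=zy+O\big(y/(\log y)^c\big)\qquad(y\ge2).\tag{1.1}$$
For $t\ge1$, put
$$S_{t,\varrho}(x):=\sum_{n\le x}\varrho(n)\Delta(n)^t,\qquad \beta:=2^tz-t,\qquad z_t:=\frac t{2^t-1},\qquad\delta:=\mathbf 1_{z=z_t}.$$
The main theorem of La Bretèche and Tenenbaum [3] states that
$$S_{t,\varrho}(x)\ll\begin{cases}x(\log x)^{\beta-1}(\log_2x)^{t+1+t\delta}&(z\ge z_t),\\ x(\log x)^{z-1}(\log_2x)^{2t+t/s}&(z=z_s<z_t).\end{cases}\tag{1.2}$$
The true order was known for $t=1$ when $z<1/2$ or $z>1+\sqrt2/2$ (see [8, ths. 64 and 67] and [1]), and for $t\ge2$ when $z>t/(2^t-2^{t/2})$ (see [3, th. 1.3]).

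Our subject is the range $z\le z_t$, in which $z\le 1$. It turns out to be governed by a second threshold,
$$z^*:=1/\log3\approx0.9102.$$
For $z^*<z\le1$, let $r=r(z)$ be the positive root of $r^2\log\frac43+r\log\frac98=\log3-1/z$, and put
$$\xi^-(z):=\frac{\log 2}{\log\{z/(z-z^*)\}},\qquad \xi^+(z):=\frac{\log 2}{\log(2/r)}.$$

**Theorem 1.1.** *Let $t\ge1$, $0<z\le z_t$ and $\varrho\in\mathcal M_z$, and let $x\to\infty$.*

(i) *If $z<z^*$, there is a constant $C_{t,\varrho}>0$ such that*
$$S_{t,\varrho}(x)\sim C_{t,\varrho}\,x(\log x)^{z-1}(\log_2x)^\delta.$$
*If moreover $z=z_t$, then, for some $K_t>0$ depending only on $t$,*
$$C_{t,\varrho}=K_t\prod_p\Big(1-\frac1p\Big)^{2^tz}\sum_{j\ge0}\frac{(j+1)^t\varrho(p^j)}{p^j}.\tag{1.3}$$

(ii) *If $z=z^*$, then*
$$S_{t,\varrho}(x)\asymp x(\log x)^{z-1}(\log_2x)^\delta(\log_3x)^t.$$

(iii) *If $z>z^*$, then, for every $\varepsilon>0$,*
$$(\log_2x)^{\delta+t\xi^-(z)-\varepsilon}\ll\frac{S_{t,\varrho}(x)}{x(\log x)^{z-1}}\ll(\log_2x)^{\delta+t\xi^+(z)+\varepsilon}.$$

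The argument for the critical curve also covers the range above it.

**Theorem 1.2.** *If $t\ge1$, $z>z_t$ and $\varrho\in\mathcal M_z$, then $S_{t,\varrho}(x)\asymp x(\log x)^{\beta-1}$.*

*Remarks.* (a) We have $z_t\le z^*$ exactly when $t\ge t^*\approx1.2405$. For these $t$, the order of $S_{t,\varrho}(x)$ is now known for all $z>0$. For example,
$$\sum_{n\le x}(2/3)^{\omega(n)}\Delta(n)^2\sim \frac{Cx\log_2x}{(\log x)^{1/3}},$$
whereas (1.2) has the factor $(\log_2x)^5$.

(b) We do not determine the exact power of $\log_2x$ in the remaining region $1\le t<t^*$, $z^*<z\le z_t$. There $\xi^+(z)\le\xi^+(1)<0.442$, and $\xi^+(z)/\xi^-(z)\to1$ as $z\to z^*$. In particular $\sum_{n\le x}\Delta(n)\ll x(\log_2x)^{1.442}$. For this last sum, the lower bound of [7] is stronger than ours.

As in [11] and [7], we compare $\Delta(n)$ with the maximum over $y$ of $\tau(n_y)/\log y$, where $\tau$ is the divisor function and $n_y$ is the $y$-friable part of $n$. We cut $n$ at the point where the maximum is attained. The primes below the cut produce a flat distribution of divisors (§5). Those above it contribute a factor that depends on the sign of $z-z^*$ (§§6–7).

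Several earlier ideas enter the proofs. Lemma 4.1 is an exponential form of the moment recursion of [15] and [11], with a restarting device that yields all moments. The two-stage argument of §5 is in the spirit of Erdős and Rényi [5]. Lemma 3.3 is the first moment argument of Erdős and Hall [4], and §7 adapts the method of Maier and Tenenbaum [13]. The trees of §6 are a crude substitute for the flags of Ford, Green and Koukoulopoulos [6]; see [10] and [14] for recent progress on clusters of fixed size.

## 2. Notation

Let $\langle a\rangle$ be the unit mass at $a$. For a finite positive measure $\nu$ on $\mathbb R$, put $Q_H(\nu):=\sup_y\nu(]y,y+H])$. Norms of functions are written $|\cdot|_1$, $|\cdot|_2$, $|\cdot|_\infty$. The $L^m$-norm of a random variable is written $\|\cdot\|_m$.

A Poisson process $\mathcal A$ on $]1,\infty[$ is called *regular* if its intensity $\lambda$ satisfies
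$$\lambda(]\alpha,\alpha+h])=z\log(1+h/\alpha)+O(\alpha^{-1-c})\qquad(\alpha\ge1,\ 0<h\le1).\tag{2.1}$$
Coincident points are regarded as distinct. By (1.1) and partial summation, this condition holds for
$$\lambda=\sum_{p>p_0}\frac{\varrho(p)}p\langle\log p\rangle\qquad(p_0\ge2).\tag{2.2}$$
Throughout, $\mathcal A$ is regular. Constants may depend on $t$, $z$, the constants in (2.1), and the order $m\ge1$ of a moment.

For $j\ge1$, the points of $I_j:=\,]e^{j-1},e^j]$ are said to have *height* $j$. From (2.1),
$$\lambda(I_j)=z+O(e^{-cj}),\qquad\int_{I_j}e^{i\vartheta a}\,d\lambda(a)\ll\frac1{|\vartheta|e^j}+(1+|\vartheta|)e^{-cj}.\tag{2.3}$$
Let $N_j$ be the number of points of height $j$, and let $\mathcal N:=(N_j)_{j\ge1}$. List the points as $a_1,a_2,\dots$ by non-decreasing height $j(i)$, in random order within each $I_j$. Given $\mathcal N$, the $a_i$ are independent, and for intervals $J$
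$$\mathbb P(a_i\in J\mid\mathcal N)\ll|J|e^{-j(i)}\qquad(|J|\ge1).\tag{2.4}$$

For integers $0\le v\le u$, let $\mathcal A(v,u)$ consist of the points with height in $]v,u]$. Let $N(v,u)$ be their number, and let $\nu_{v,u}$ be the convolution of the measures $\langle0\rangle+\langle a\rangle$ over $a\in\mathcal A(v,u)$. Let $\Sigma_u$ be the sum of the points of $\mathcal A(0,u)$. Put
$$D(v,u):=Q_{e^v}(\nu_{v,u}),\qquad D_u:=D(0,u),\qquad R_u:=2+e^{-u}\Sigma_u,$$
$$T_u:=2^{N(0,u)}e^{-u},\qquad T_u^*:=\max_{0\le j\le u}T_j.$$
The $T_j$ are distinct because $\log 2$ is irrational. Since $\nu_{0,k}$ has mass $e^kT_k$ and is supported in $[0,\Sigma_k]$, we have
$$T_kD(k,u)/R_k\le D_u\le R_kD_kD(k,u)\qquad(0\le k\le u).\tag{2.5}$$
The first inequality is the pigeonhole principle. The second follows from $D_u\le D_kQ_{\Sigma_k+1}(\nu_{k,u})$.

Finally, put
$$Z_k:=\mathbb E\,T_k^t=\exp\big\{(2^t-1)\lambda(]1,e^k])-tk\big\}\asymp e^{(\beta-z)k},\qquad d\mathbb P_k:=\frac{T_k^t}{Z_k}\,d\mathbb P.$$
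Thus $\mathbb P_0=\mathbb P$. Under $\mathbb P_k$, the process is Poisson, with intensity multiplied by $2^t$ on $]1,e^k]$. We shall use three facts, all uniform in $k$.

- The conditional law given $\mathcal N$ is the same under $\mathbb P_k$ as under $\mathbb P$.
- We have $\|R_u\|_m\ll1$, since $R_u\le2+\sum_{j\le u}e^{j-u}N_j$.
- The process $e^{-k}\mathcal A(k,\infty)$ is regular, as one sees by summing (2.1) over at most $2e^k$ intervals.

## 3. Basic lemmas

**Lemma 3.1.** *Let $\lambda$ be given by (2.2) with $p_0=2$, and let $L:=\lceil\log_2x\rceil$. Then*
$$S_{t,\varrho}(x)\asymp x(\log x)^{z-1}\,\mathbb E D_L^t.$$

*Proof.* By [3, lemma 3.1], which extends [8, th. 61], we have $S_{t,\varrho}(x)\asymp x\mathfrak S/\log x$. Here $\mathfrak S$ is the sum of $\varrho(n)\Delta(n)^t/n$ over squarefree $n$ with all prime factors below $x$. As $\Delta(n)\le\Delta(np)\le2\Delta(n)$, we may instead let the primes range over $2<p\le\exp e^L$.

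Put $\Pi_L:=\exp\lambda(]1,e^L])\asymp(\log x)^z$. The configurations without repeated points contribute exactly $\mathfrak S$ to $\Pi_L\mathbb ED_L^t$. Deleting a point divides $D_L$ by at most $2$, so
$$\mathfrak S\le\Pi_L\mathbb ED_L^t\le\mathfrak S\prod_p\Big(1+\sum_{j\ge2}\frac{(2^t\varrho(p)/p)^j}{j!}\Big)\ll\mathfrak S.\qquad\square$$

**Lemma 3.2.** *Let $z\ge z_t$. There are $\theta\in\,]0,1[$ and $c_1>0$ such that*
$$\mathbb E_k(T_w/T_v)^\theta\ll e^{-c_1(v-w)}\qquad(0\le w\le v\le k).\tag{3.1}$$
*If $z=z_t$, we also have*
$$\mathbb P_k\big(\exists j:\ |j-k|>M,\ T_j>T_k\big)\ll e^{-c_1M},\tag{3.2}$$
*and $\mathbb P_k(T_k=\sup_jT_j)\gg1$ for large $k$.*

*Proof.* The logarithm of the left side of (3.1) is $(v-w)\{\theta-2^tz(1-2^{-\theta})\}+O(1)$. The expression in braces is negative for small $\theta$, since $2^tz\log2\ge t\log2/(1-2^{-t})>1$.

If $z=z_t\le1$, then $z(2^\theta-1)<\theta$. After decreasing $c_1$, we get in the same way $\mathbb E_k(T_v/T_w)^\theta\ll e^{-c_1(v-w)}$ for $k\le w\le v$. Markov's inequality gives (3.2).

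For the last assertion, condition on $N_k=M$ and $N_{k+1}=\dots=N_{k+M}=0$. This event has probability $\gg_M1$ for large $k$. It forces $T_{k-1}=e2^{-M}T_k$ and $T_{k+M}=e^{-M}T_k$. By the two moment bounds, some $T_j$ then exceeds $T_k$ with conditional probability $\ll2^{-\theta M}$. It remains to fix $M$ large. $\square$

**Lemma 3.3.** *Let $z<z^*$ and $H\ge1$. Consider finitely supported sequences $(e_i)$.*

(i) *The probability that $|\sum e_ia_i|\le H$ for some $e_i\in\{-1,0,1\}$, not all zero at heights $>M$, tends to $0$ as $M\to\infty$.*

(ii) *The probability that $|\sum e_ia_i-y|\le H$ for some $e_i\in\{0,1,2\}$ tends to $0$ as $y\to\infty$.*

*The rates depend only on $H$, $z$ and the constants in (2.1).*

*Proof.* In either case, (2.4) shows that, given $\mathcal N$, a solution with last non-zero index $i$ exists with probability $\ll3^iHe^{-j(i)}$. The sum over $j(i)>M$ is $\ll H\sum_{j>M}3^{N(0,j)}e^{-j}$. For $0<\theta<1$, the moment of order $\theta$ of this series is
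$$\ll\sum_{j>M}\exp\big(j\{z(3^\theta-1)-\theta\}\big).$$
This tends to $0$ if $\theta$ is small, which proves (i). In (ii), any other solution requires $2\Sigma_M\ge y-H$. For fixed $M$, this has probability tending to $0$. $\square$

## 4. A maximal inequality

**Lemma 4.1.** *Let $f_0:\mathbb Z\to\mathbb R^+$ be summable. Let $b_1,\dots,b_N$ be independent integer-valued random variables with $\sup_n\mathbb P(b_i=n)\le\pi_i$. Put $f_i:=f_{i-1}+f_{i-1}(\cdot-b_i)$ and $P:=\sum_i2^i\pi_i$. Then*
$$\big\||f_N|_\infty\big\|_m\ll_m\big(|f_0|_\infty+P|f_0|_1\big)\log(1+1/\pi_N).$$

*Proof.* For $s>0$, put $g_i:=e^{sf_i}-1$ and $Y_i(s):=P2^{-i}|g_i|_1$. The identity
$$g_i=g_{i-1}+g_{i-1}(\cdot-b_i)+g_{i-1}\,g_{i-1}(\cdot-b_i)$$
shows that $Y_i(s)$ is non-decreasing in $i$, and that
$$\mathbb E\big(Y_i(s)-Y_{i-1}(s)\mid b_1,\dots,b_{i-1}\big)\le\frac{2^i\pi_i}{4P}Y_{i-1}(s)^2.\tag{4.1}$$
By convexity of the exponential, we also have
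$$Y_i(s/2)\le\tfrac12Y_{i-1}(s).\tag{4.2}$$

Let $\eta:=2^{-m-1}$ and $s_0:=\eta/\{2|f_0|_\infty+2P|f_0|_1\}$, so that $Y_0(s_0)\le\eta$. Start with $s=s_0$ and reveal the $b_i$ one at a time. Whenever $Y_i(s)>2\eta$, halve $s$. By (4.2), this restores the inequality $Y_i(s)\le\eta$.

By (4.1), the conditional expectation of the increase of $Y_i(s)$ from one restart up to the next, or up to time $N$, is at most $\eta^2$. A further halving needs an increase of at least $\eta$, so it has conditional probability at most $\eta$. The total number $J$ of halvings therefore satisfies $\mathbb P(J\ge l)\le\eta^l$, whence $\mathbb E2^{mJ}\le2$.

At the end we have $Y_N(2^{-J}s_0)\le1$. Hence
$$\exp\big(2^{-J}s_0|f_N|_\infty\big)\le1+2^N/P\le1+1/\pi_N.\qquad\square$$

For a function $h$ on $\mathbb R$, put $|h|_{(w)}:=\sum_{n\in\mathbb Z}\sup_{n\le ye^{-w}<n+1}|h(y)|$.

**Corollary 4.2.** *Let $0\le w\le v\le u$, and let $h$ be a random function depending only on $\mathcal A(0,v)$. Then*
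$$|h*\nu_{v,u}|_\infty\le\Lambda\big\{|h|_\infty+e^{w-v}|h|_{(w)}T_u^*/T_v\big\},\tag{4.3}$$
*where $\|\Lambda\|_m\ll(1+u-w)^3$ under every $\mathbb P_k$. In particular,*
$$\|T_wD(w,u)/T_u^*\|_m\ll(1+u-w)^3.\tag{4.4}$$

*Proof.* Condition on $\mathcal N$ and $\mathcal A(0,v)$. We may assume that $N:=N(v,u)\ge1$. Let $f_0(n)$ be the $n$-th term of $|h|_{(w)}$, and let the $b_i$ be the numbers $\lfloor ae^{-w}\rfloor$ for $a\in\mathcal A(v,u)$. The rounding errors add up to less than $N$, so $|h*\nu_{v,u}|_\infty\le(N+1)|f_N|_\infty$.

By (2.4), we may take $\pi_i=Ce^{w-j}$ for a point of height $j$. Then $P\ll Ne^{w-v}T_u^*/T_v$ and $\log(1+1/\pi_N)\ll1+u-w$. Apply Lemma 4.1, and average using $\|N+1\|_{2m}\ll1+u-w$. For (4.4), take $v=w$ and $h=\mathbf 1_{[0,e^w[}$. $\square$

## 5. Flatness below the maximum

In this section $z\ge z_t$, and all moments are taken under $\mathbb P_k$. A continuous real function $\psi$ is called *admissible* if $\psi(y)\ll1/(1+y^2)$ and $\widehat\psi$ has compact support. We write $\psi_w(y):=e^{-w}\psi(ye^{-w})$.

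**Lemma 5.1.** *Let $\psi$ be admissible, with $\widehat\psi=0$ near the origin. For each $m$ there is $\kappa_m>0$ such that*
$$\big\||\psi_w*\nu_{0,k}|_\infty/T_k^*\big\|_m\ll_\psi e^{-\kappa_m(k-w)}\qquad(0\le w\le k).$$

*Proof.* Put $v:=\lfloor(w+k)/2\rfloor$, $h:=e^w\psi_w*\nu_{w,v}$ and $Y:=2^{-N(w,v)}|h|_{(w)}$. The decay of $\psi$ gives $|h|_\infty\ll D(w,v)$. By (4.3),
$$\frac{|\psi_w*\nu_{0,k}|_\infty}{T_k^*}\le\frac{T_w|h*\nu_{v,k}|_\infty}{T_k^*}\ll\Lambda\Big\{\frac{T_wD(w,v)}{T_v^*}\cdot\frac{T_v^*}{T_k^*}+Y\Big\}.$$
By (4.4) and Hölder's inequality, it suffices to show that all moments of $T_v^*/T_k^*$ and of $Y$ decay exponentially in $k-w$. For the first, (3.1) gives
$$\mathbb E_k(T_v^*/T_k^*)^m\le\sum_{j\le v}\mathbb E_k(T_j/T_k)^\theta\ll e^{-c_1(k-v)}.$$

We turn to $Y$. We have $h=h*g_w$, where $g$ is a Schwartz function with $\widehat g=1$ on the support of $\widehat\psi$. Hence $|h|_{(w)}\ll e^{-w}|h|_1$, and in particular $Y\ll1$.

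For $|\vartheta|\asymp e^{-w}$, estimate (2.3) yields
$$\mathbb E_k\frac{|\widehat\nu_{w,v}(\vartheta)|^2}{2^{N(w,v)}}=\mathbb E_k\prod_{a\in\mathcal A(w,v)}(1+\cos\vartheta a)=\exp\Big\{2^t\int_{]e^w,e^v]}\cos(\vartheta a)\,d\lambda(a)\Big\}\ll1.$$
By Plancherel's formula, $V:=e^{-w}2^{-N(w,v)}|h|_2^2$ therefore has bounded expectation. We estimate $|h|_1$ by the Cauchy–Schwarz inequality on $[-e^v,\Sigma_v+e^v]$, and by the decay of $\psi$ outside this interval. This gives
$$Y\ll e^{w-v}+(R_vV\,T_w/T_v)^{1/2}.$$
Put $A:=e^{c_1(v-w)/4}$. By Markov's inequality and (3.1), outside an event of probability $O(1/A)$ we have $R_v\le A$, $V\le A$ and $T_w/T_v\le A^{-3}$. Since $Y\ll1$, it follows that $\mathbb E_kY^m\ll e^{w-v}+A^{-1/2}$. $\square$

Fix an admissible Schwartz function $\varphi$ with $\widehat\varphi=1$ near $0$. For $0<\eta\le1/2$, the Beurling–Selberg construction [16] provides admissible functions $\chi^\pm$ with
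$$\chi^-\le\mathbf 1_{[0,1[}\le\chi^+,\qquad\int\chi^\pm=1\pm\eta.\tag{5.1}$$

**Proposition 5.2.** *For admissible $\chi$ and $0\le w\le k$, we have*
$$\big\||(\chi-\chi*\varphi_w)*\nu_{0,k}|_\infty/T_k^*\big\|_m\ll_\chi e^{-\kappa_m(k-w)}.\tag{5.2}$$
*Moreover, $\|D_k/T_k^*\|_m\ll1$.*

*Proof.* With $\psi:=\varphi_0-\varphi_1$, we have
$$\chi-\chi*\varphi_w=(\chi-\chi*\varphi)+\sum_{0\le j<w}\chi*\psi_j.$$
Lemma 5.1 applies to $\chi-\chi*\varphi$ and to $\psi$, and (5.2) follows. For the second assertion, take $\chi=\chi^+$ and $w=k$, and note that $|\chi*\varphi_k*\nu_{0,k}|_\infty\ll T_k$. $\square$

## 6. Bounding clusters

In §§6–7 we assume $z\le1$ and work under $\mathbb P$. Fix a small $\varepsilon>0$ and put
$$\mathcal L^\pm(u):=\begin{cases}1&(z<z^*),\\ \log(u+2)&(z=z^*),\\ (u+1)^{\xi^\pm(z)\pm\varepsilon}&(z>z^*).\end{cases}$$
We also write
$$\mathfrak a:=z\log3-1,\qquad\mathfrak b:=z\log\tfrac43,\qquad\mathfrak c:=1-z\log2.$$
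Note that $\mathfrak c>\mathfrak b$, since $\log\frac83<1$.

A *cluster* is a non-empty family of finite sets $B$ of indices whose sums $\sum_{i\in B}a_i$ lie in one interval $]y,y+1]$. Thus $D_u$ is the largest size of a cluster drawn from $\mathcal A(0,u)$.

We attach a labelled binary tree to each cluster. A cluster with one member gives a leaf, whose label and height are $0$. Otherwise, let $i$ be the largest index on which the members do not all agree. The root has label $i$ and height $j(i)$. Its two subtrees are those of the members omitting $i$ and of the members containing $i$.

**Lemma 6.1.** *Fix $K\ge2$, let $u$ be large, and put $E:=\sqrt u\log u$. For some $c_2>0$, the following holds outside an event of probability $\ll_Ke^{-c_2(\log u)^2}$. Every cluster in $\mathcal A(0,u)$ with between $2$ and $K$ members satisfies*
$$\mathfrak cY\le\mathfrak a\ell+\mathfrak b\ell'+O_K(E).\tag{6.1}$$
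*Here $\ell$ is the height of the root, $\ell'$ is the larger height of its two children, and $Y$ is the sum of the heights of all nodes other than the root.*

*Proof.* By the Poisson tail bound, we may assume that $N(0,j)\le zj+E$ for all $j\le u$. We condition on $\mathcal N$.

Let $\mathcal T$ be a labelled tree with root label $i$. For $n\ge i$, the number of clusters with indices in $[1,n]$ and tree $\mathcal T$ has the form $2^n\mu(\mathcal T)$. The factor $\mu(\mathcal T)$ depends only on $a_1,\dots,a_i$, because the members agree beyond $i$. For a leaf, $\mu=1$.

Suppose that $\mathcal T$ has subtrees $\mathcal T_0,\mathcal T_1$, and let $i'$ be the larger of their root labels. A cluster in $[1,i]$ with tree $\mathcal T$ is determined by two clusters in $[1,i-1]$ with trees $\mathcal T_0,\mathcal T_1$. Such a pair confines $a_i$ to an interval of length $2$. By (2.4),
$$\mathbb E\big(\mu(\mathcal T)\mid a_1,\dots,a_{i-1}\big)\ll2^ie^{-\ell}\mu(\mathcal T_0)\mu(\mathcal T_1).$$
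The indices in $]i',i[$ affect the position of this interval only through a sum with coefficients in $\{-1,0,1\}$. Hence $3^{i-1-i'}4^{i'}\mu(\mathcal T_0)\mu(\mathcal T_1)$ intervals suffice, and
$$\mathbb P\big(\mu(\mathcal T)>0\mid a_1,\dots,a_{i-1}\big)\ll\Xi(\mathcal T):=3^i(4/3)^{i'}e^{-\ell}\mu(\mathcal T_0)\mu(\mathcal T_1).$$

There are $u^{O_K(1)}$ relevant trees. So, outside an event of probability $\ll u^{O_K(1)}e^{-E}$, every tree that occurs and is not a leaf satisfies
$$\mu(\mathcal T)\le e^E2^ie^{-\ell}\mu(\mathcal T_0)\mu(\mathcal T_1),\qquad\Xi(\mathcal T)\ge e^{-E}.$$
Since $2^ie^{-\ell}\le e^{-\mathfrak c\ell+E}$, iterating the first inequality gives $\mu(\mathcal T_0)\mu(\mathcal T_1)\le e^{-\mathfrak cY+2KE}$. Inserting this in the second gives (6.1). $\square$

**Proposition 6.2.** *We have $\|D_u/T_u^*\|_m\ll\mathcal L^+(u)$ for $u\ge0$.*

*Proof.* If every cluster in $\mathcal A(0,u)$ has at most $n$ distinct traces on $\mathcal A(u',u)$, then $D_u\le nD_{u'}$. Moreover, members with distinct traces form a cluster whose internal nodes all have height $>u'$.

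We show that, for large $u$ and outside the exceptional event of Lemma 6.1,
$$D_u/\mathcal K(u)\le D_{u'}/\mathcal K(u').\tag{6.2}$$
Here $u'<u$ tends to infinity with $u$, and $\mathcal K(u)\asymp\mathcal L^+(u)$ for large $u$.

*The case $z<z^*$.* Take $K=2$. As $\mathfrak a<0$, (6.1) gives $\ell\ll E$. So (6.2) holds with $u'=u-1$ and $\mathcal K=1$.

*The case $z=z^*$.* For a cluster with three members we have $Y=\ell'$, and (6.1) gives $(\mathfrak c-\mathfrak b)\ell'\ll E$. Hence $D_u\le2D_{u'}$ with $u'=\lfloor C\sqrt u\log u\rfloor$. The function $\mathcal K(u):=\log u-3\log_2u$ satisfies $2\mathcal K(u')\le\mathcal K(u)$ for large $u$, and (6.2) follows.

*The case $z>z^*$.* Put $\xi:=\xi^+(z)+\varepsilon$. For a large constant $A$, take $K:=\lfloor A^\xi\rfloor+1$ and $u':=\lfloor u/A\rfloor$. Suppose that a cluster has $K$ members with distinct traces. Fix $\mathfrak a_1$ slightly larger than $\mathfrak a$. For large $u$, (6.1) gives $\mathfrak cY\le\mathfrak a_1\ell+\mathfrak b\ell'$ at each internal node of its tree.

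Let $H_d$ be the sum of the heights of the nodes of depth at least $d$. We bound $\ell'$ by the sum of the two children's heights, and sum over the nodes of depth $d$. This gives
$$\mathfrak cH_{d+1}\le\mathfrak a_1(H_d-H_{d+1})+\mathfrak b(H_{d+1}-H_{d+2}).$$
Let $r_1\in\,]0,1[$ solve $\mathfrak br_1^2+(\mathfrak c+\mathfrak a_1-\mathfrak b)r_1=\mathfrak a_1$. The last inequality can be rewritten as
$$\mathfrak a_1H_{d+1}+\mathfrak br_1H_{d+2}\le r_1(\mathfrak a_1H_d+\mathfrak br_1H_{d+1}).$$
The inequality at the root gives $H_0\ll u$, so $H_d\ll ur_1^d$. The number of internal nodes of depth $d$ is thus $\ll\min(2^d,Ar_1^d)$. Summing over $d$, we get
$$K\ll A^{\log2/\log(2/r_1)},$$
with a constant independent of $A$. Since $\mathfrak c+\mathfrak a-\mathfrak b=z\log\frac98$, we have $r_1\to r(z)$ as $\mathfrak a_1\to\mathfrak a$. We may therefore make the exponent smaller than $\xi$, and then reach a contradiction by taking $A$ large. Hence $D_u\le A^\xi D_{u'}$, and (6.2) holds with $\mathcal K(u)=u^\xi$.

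To conclude, let $U$ be the maximum of a large constant and of all exceptional values of $u$. Then $\mathbb P(U\ge j)$ decreases faster than any power of $j$. Iterating (6.2) gives $D_u\ll\mathcal L^+(u)D_{\min(u,U)}$. By the Cauchy–Schwarz inequality and (4.4) with $w=0$,
$$\mathbb E\Big(\frac{D_{\min(u,U)}}{T_u^*}\Big)^m\le\sum_{j\le u}\|D_j/T_j^*\|_{2m}^m\,\mathbb P(U\ge j)^{1/2}\ll1.\qquad\square$$

## 7. Constructing clusters

**Lemma 7.1.** *Let $z\ge z^*$, and let $v$ be a large integer. If $z=z^*$, put $u:=\lceil v^2(\log v)^4\rceil$. If $z>z^*$, put $u:=\lceil Av\rceil$, where $A>z/(z-z^*)$ is fixed. With probability $1-O((\log v)^{-2})$, two distinct subsets of $\mathcal A(v,u)$ have sums differing by at most $1/v$.*

*Proof.* Put
$$W_j:=N(v,j)\log3-(j-v),\qquad N^*:=\max_{v<j\le u}N_j,\qquad l:=\lceil\tfrac1{10}\log v\rceil.$$
The $N_j$ have bounded exponential moments of every order, and $u\le v^3$. Hence $\mathbb Ee^{CN^*}=v^{o(1)}$ for each fixed $C>0$.

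Let $\sigma_j$ be the convolution of the measures $\frac13(\langle-a\rangle+\langle0\rangle+\langle a\rangle)$ over $a\in\mathcal A(v,j)$. Let $\mathcal E_j$ be the closed $1/v$-neighbourhood of its support. The function $g:=\sigma_j*\frac v2\mathbf 1_{[-1/v,1/v]}$ has integral $1$, so $|\mathcal E_j|\,|g|_2^2\ge1$. Majorising the indicator by a multiple of the Fejér kernel, we obtain
$$|\mathcal E_j|\gg e^j/G_j,\qquad G_j:=e^j\int_{-v}^v|\widehat\sigma_j(\vartheta)|^2\,d\vartheta.\tag{7.1}$$

We have $(1+2\cos y)^2=3+4\cos y+2\cos2y$. Therefore (2.3) gives, for some constant $C\ge1$,
$$\mathbb E\big(|\widehat\sigma_j(\vartheta)|^2\mid\mathcal N\big)\le3^{-N(w,j)}e^{CN^*}\qquad(v\le w\le j\le u,\ \ e^{-w-1}<|\vartheta|\le v).$$
Splitting the integral at the points $\pm e^{-w}$, we deduce that
$$\mathbb E(G_j\mid\mathcal N)\ll e^{CN^*}\Big\{1+ve^{v-W_j}+\sum_{v\le w<j}e^{W_w-W_j}\Big\}.\tag{7.2}$$

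Let $\mathcal G$ be the event that $e^{CN^*}\le v^{1/10}$ and $\max_{v\le j\le u-l}W_j\ge v+v^{3/4}$. Its complement has probability $\ll(\log v)^{-2}$. For $z>z^*$, this follows from Chebyshev's inequality, since $\mathfrak a(A-1)>1$. For $z=z^*$, (2.3) shows that $(W_j)$ is within $O(e^{-cv})$, in total variation, of a centred walk with identically distributed steps. Such a walk stays below $h\ge1$ for $n$ steps with probability $O(h/\sqrt n)$; see [12, §5.1].

Consider the levels $h=v+nv^{1/4}$, with $n$ an integer in $[1,\sqrt v]$. Let $j_h$ be the first $j$ with $W_j\ge h$. On $\mathcal G$, these times are distinct and at most $u-l$. We have
$$\mathbb Ee^{W_{w+1}-W_w}=e^{2\lambda(I_{w+1})-1}\ge2,$$
because $2z^*-1>\log2$. Optional stopping at $j':=\min(j_h,u)$ therefore gives
$$\mathbb E\sum_{v\le w<j'}e^{W_w}\le\mathbb Ee^{W_{j'}}\le e^h\,\mathbb E3^{N^*}\ll e^hv^{1/10}.$$
By (7.2), $\mathbb E(\mathbf 1_{\mathcal G}G_{j_h})\ll v^{1/5}$. So, on $\mathcal G$ and outside an event of probability $O(v^{-1/10})$, the average of $G_{j_h}$ over the levels is at most $v^{3/10}$. By convexity we then have
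$$\sum_h1/G_{j_h}\gg v^{1/5}.\tag{7.3}$$

For $v+l\le J\le u$, call $J$ *successful* if $a-a'\in\mathcal E_{J-l}$ for two points $a,a'$ of height $J$. One success proves the lemma. Let $p_J$ be the probability of success given $\mathcal A(v,J-1)$.

If $\mathcal E_{J-l}\subset[-e^J/10,e^J/10]$, which holds on $\mathcal G$, then $p_J\gg e^{-J}|\mathcal E_{J-l}|$. Indeed, with probability $\gg1$ we have $N_J=2$ and $\frac12e^J\le a'\le\frac45e^J$. The set $a'+\mathcal E_{J-l}$ is then a union of disjoint subintervals of $I_J$ of length at least $2/v$, and (2.1) applies to each of them.

Thus (7.1) and (7.3) give $\sum_Jp_J\gg v^{1/10}$. On the other hand, the indicator of no success up to time $J$, multiplied by $\exp\sum_{i\le J}p_i$, is a supermartingale. So the probability that there is no success while $\sum_J p_J\ge y$ is at most $e^{-y}$. This completes the proof. $\square$

**Proposition 7.2.** *For each $\eta>0$ there is $c_3>0$ such that $\mathbb P(D_u\ge c_3\mathcal L^-(u))\ge1-\eta$ for all $u\ge0$.*

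*Proof.* We may assume $z\ge z^*$. Start from a large $v_0$, and let $v_{n+1}$ be the value of $u$ attached to $v_n$ by Lemma 7.1. The sums $\sum(\log v_n)^{-2}$ and $\sum1/v_n$ are as small as we please. So, with probability at least $1-\eta$, every $\mathcal A(v_n,v_{n+1})$ contains a pair of subsets as in the lemma.

Choosing one subset from each pair shows that $D_{v_n}\ge2^n$. If $z=z^*$, we have $\log v_n\ll2^n$. If $z>z^*$, we have $v_n\ll A^n$, and we take $A$ close to $z/(z-z^*)$. $\square$

## 8. Proof of Theorem 1.1(ii), (iii) and of Theorem 1.2

By Lemma 3.1, it suffices to prove that every regular process satisfies, for large $L$,
$$L^\delta\mathcal L^-(L)^t\ll\mathbb ED_L^t\ll L^\delta\mathcal L^+(L)^t\qquad(z\le z_t),\tag{8.1}$$
and $\mathbb ED_L^t\asymp e^{(\beta-z)L}$ when $z>z_t$.

Suppose first that $z<z_t$. Choose $t'>t$ with $z<z_{t'}$. Then $\mathbb E(T_L^*)^{t'}\le\sum_j\mathbb ET_j^{t'}\ll1$. The upper bound in (8.1) follows from Hölder's inequality and Proposition 6.2. The lower bound follows from Proposition 7.2.

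Now let $z\ge z_t$. Splitting according to the position of the maximum of $T_j$, we get
$$\mathbb ED_L^t=\sum_{0\le k\le L}Z_k\,\mathbb E_kX_k^t,\qquad X_k:=\mathbf 1_{T_k=T_L^*}\,D_L/T_k.\tag{8.2}$$
By (2.5),
$$X_k\le R_k\cdot\frac{D_k}{T_k^*}\cdot\frac{D(k,L)}{\max_{k\le j\le L}T_j/T_k}.$$
Under $\mathbb P_k$, the first two factors have bounded moments, by §2 and Proposition 5.2. The third is the quotient $D_{L-k}/T^*_{L-k}$ for the regular process $e^{-k}\mathcal A(k,\infty)$. Hence (4.4) and Proposition 6.2 give, under $\mathbb P_k$,
$$\|X_k\|_m\ll\begin{cases}(1+L-k)^3&(z>z_t),\\ \mathcal L^+(L-k)&(z=z_t).\end{cases}\tag{8.3}$$
Since $Z_k\asymp e^{(\beta-z)k}$, both upper bounds follow from (8.2).

If $z>z_t$, then (2.5) with $k=u=L$ gives $\mathbb ED_L^t\ge Z_L\mathbb E_LR_L^{-t}\gg Z_L$, as required.

If $z=z_t$, let $k\le L/2$ be large. By Lemma 3.2, the event $T_k=T_L^*$ has $\mathbb P_k$-probability bounded below. By Markov's inequality and Proposition 7.2, the events $R_k\le C$ and $D(k,L)\ge c_3\mathcal L^-(L-k)$ can be given probability arbitrarily close to $1$. On the intersection of these three events, (2.5) gives $X_k\gg\mathcal L^-(L)$. Summing over $k$ in (8.2) completes the proof of (8.1). $\square$

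## 9. Proof of Theorem 1.1(i)

In this section $z<z^*$ and $z\le z_t$. For an integer $q\ge1$, put
$$\nu^{(q)}:=\sum_{d\mid q}\langle\log d\rangle,\qquad F_L:=Q_1(\nu^{(q)}*\nu_{0,L})^t.$$
Then $F_L$ is non-decreasing in $L$, and $D_L^t\le F_L\le\tau(q)^tD_L^t$.

**Proposition 9.1.** *For fixed $q$, we have $\mathbb EF_L\sim C(q)L^\delta$ with $C(q)>0$. If $\delta=1$, then $C(q)=K'_t\,\tau(q)^t\lim_kZ_k$, where $K_t'$ depends only on $t$.*

*Proof.* If $\delta=0$, this follows from monotonicity and (8.1). Let $\delta=1$. Then $Z_k$ converges, by (2.3). As in (8.2),
$$\mathbb EF_L=\sum_{k\le L}Z_k\mathbb E_kX^t,\qquad X:=\mathbf 1_{T_k=T_L^*}\,Q_1(\nu^{(q)}*\nu_{0,L})/T_k.$$
All moments of $X$ are bounded, by (8.3). It thus suffices to show that $X/\tau(q)$ has, under $\mathbb P_k$, a limit law depending only on $t$ as $\min(k,L-k)\to\infty$. Positivity of the constant then follows from (8.1).

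Let $\varepsilon>0$. We choose large integers $M_1,M_2,M_3$ in turn, and put
$$u:=k+M_1,\qquad w:=k-M_2,\qquad w':=w-M_3,\qquad \nu:=\nu^{(q)}*\nu_{0,u}.$$
Each of the next three steps holds outside an event of probability $O(\varepsilon)$, once $k$ and $L-k$ are large.

*Removing the large points.* Choose $H$ so that $\Sigma_k+\log q+1\le He^k$ with probability at least $1-\varepsilon$. Apply Lemma 3.3(i) to $e^{-k}\mathcal A(k,\infty)$. If $M_1$ is large, all sums counted by $\nu^{(q)}*\nu_{0,L}$ in a given unit interval use the same subset of $\mathcal A(u,L)$. Hence $Q_1(\nu^{(q)}*\nu_{0,L})=Q_1(\nu)$. By (3.2), the event $T_k=T_L^*$ coincides with
$$\mathcal B:=\{T_j\le T_k\text{ whenever }|j-k|\le M_1\}.$$
We work on this event from now on, so that $T_k^*=T_k$.

*Smoothing.* Choose $\eta$ so that $\eta X\le\varepsilon$ with probability at least $1-\varepsilon$, and take $\chi^\pm$ as in (5.1). The mass of $\nu^{(q)}*\nu_{k,u}$ is bounded in probability. So (5.2) gives, for large $M_2$,
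$$|\chi^\pm*\nu-\chi^\pm*\varphi_w*\nu|_\infty\le\varepsilon T_k.$$
Also $|\chi^\pm*\varphi_w-(1\pm\eta)\varphi_w|_\infty=o(e^{-w})$ as $k\to\infty$, while $\nu(\mathbb R)e^{-w}/T_k$ is bounded in probability. By (5.1), it follows that
$$X=\sup(\varphi_w*\nu)/T_k+O(\varepsilon).$$

*Removing the small points.* By the mean value theorem,
$$\big|\varphi_w*\nu-\tau(q)2^{N(0,w')}\varphi_w*\nu_{w',u}\big|_\infty\ll\nu(\mathbb R)e^{-2w}(\Sigma_{w'}+\log q).$$
This is $O(\varepsilon T_k)$ if $M_3$ is large.

Altogether, outside an event of probability $O(\varepsilon)$,
$$X/\tau(q)=\mathbf 1_{\mathcal B}\,2^{-N(w',k)}e^k\sup(\varphi_w*\nu_{w',u})+O(\varepsilon).$$
The main term is a fixed function of the configuration $e^{-k}\mathcal A(w',u)$. It is continuous in the points once their heights are given. By (2.1), this configuration converges in law to a Poisson process with intensity $2^tz\,da/a$ on $]e^{-M_2-M_3},1]$ and $z\,da/a$ on $]1,e^{M_1}]$.

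Since $\varepsilon$ is arbitrary, the laws of $X/\tau(q)$ satisfy Cauchy's criterion for the Lévy–Prokhorov distance, and so converge. The same $M_1,M_2,M_3$ can be used for any two choices of $(\lambda,q)$. Hence the limit depends only on $t$. $\square$

We now return to integers. Fix $\varepsilon\in\,]0,1[$, and let $\mathcal R$ be the set of $n$ such that $n^2$ has a divisor in $[\varepsilon x/e,\,ex]$. Put
$$\mathcal S(x):=\sum_{n\le x}\frac{\varrho(n)\Delta(n)^t}n.$$

**Proposition 9.2.** *We have $\mathcal S(x)\sim C'(\log x)^z(\log_2x)^\delta$ with $C'>0$. If $\delta=1$, then $C'$ has the form (1.3). The integers in $\mathcal R$ contribute $o(\mathcal S(x))$ to $\mathcal S(x)$.*

*Proof.* Take $\lambda$ as in (2.2), with $p_0$ large and fixed, and let $L:=\lceil\log_2x\rceil$. Write $\lambda(]1,e^L])=zL+b+o(1)$, so that $\Pi_L:=\exp\lambda(]1,e^L])\sim e^{zL+b}$.

Deleting repeated primes, as in Lemma 3.1, shows that those exceeding $p_0$ account for a proportion $O(1/p_0)$, both in $\mathcal S(x)$ and in the Poisson model. Hence
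$$\mathcal S(x)=\{1+O(1/p_0)\}\,\Pi_L\sum_q\frac{\varrho(q)}q\,\mathbb E\big(F_L\mathbf 1_{\Sigma_L+\log q\le\log x}\big).\tag{9.1}$$
Here $q$ runs over the $p_0$-friable integers, and the implied constant is independent of $p_0$. Since $\sum_q\varrho(q)\tau(q)^t/q<\infty$, dominated convergence allows us to treat each $q$ separately.

Put $L':=L-\lfloor\sqrt L\rfloor$. By Proposition 9.1, $\mathbb E(F_L-F_{L'})=o(L^\delta)$. Adding a point multiplies $F_{L'}$ by at most $2^t$, so Mecke's formula for Poisson processes gives
$$\mathbb E(F_{L'}\Sigma_{L'})\le2^t\,\mathbb EF_{L'}\int_{]1,e^{L'}]}a\,d\lambda(a)\ll e^{L'}L^\delta.$$
For fixed large $H$, we may therefore replace $F_L$ by
$$F':=F_{L'}\mathbf 1_{\Sigma_{L'}\le He^{L'}},$$
with an error $\{O(1/H)+o(1)\}L^\delta$ in the mean. The variable $F'$ is independent of $\mathcal A(L',L)$.

The variable $e^{-L}(\Sigma_L-\Sigma_{L'})$ converges in law to the sum of the points of a Poisson process with intensity $z\,da/a$ on $]0,1]$. This is the generalised Dickman law. Its distribution function is continuous, and equals $\gamma_zy^z$ for $0\le y\le1$, where $\gamma_z>0$ depends only on $z$. We take $y=e^{-L}\log x\in\,]1/e,1]$, and let $x$ and then $H$ tend to infinity. The expectation in (9.1) is thus
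$$\{\gamma_zC(q)+o(1)\}\,e^{-zL}(\log x)^zL^\delta.$$

It follows that the upper and lower limits of $\mathcal S(x)/\{(\log x)^zL^\delta\}$ are both equal to
$$\{1+O(1/p_0)\}\,\gamma_ze^b\sum_q\varrho(q)C(q)/q.\tag{9.2}$$
They are finite, positive and independent of $p_0$. Letting $p_0\to\infty$, we see that they coincide.

If $\delta=1$, then $\lim Z_k=e^{(2^t-1)b}$, and the main term of (9.2) is
$$\gamma_zK_t'\,e^{2^tb}\prod_{p\le p_0}\sum_{j\ge0}\frac{(j+1)^t\varrho(p^j)}{p^j}.$$
By the definition of $b$ and Mertens' formula, its limit has the form (1.3).

Finally, consider the contribution of $\mathcal R$. Up to $O(\mathcal S(x)/p_0)$, we may again pass to the model, and we may replace $F_L$ by $F'$ as above. If $F'\ne0$ and $x$ is large, membership of $\mathcal R$ implies
$$\Big|\sum_{a_i\in\mathcal A(L',L)}e_ia_i-\log x\Big|\le3He^{L'}\quad\text{for some }e_i\in\{0,1,2\}.$$
This event is independent of $F'$. It has probability $o(1)$, by Lemma 3.3(ii) applied to $e^{-L'}\mathcal A(L',\infty)$. Letting $x$, $H$ and $p_0$ tend to infinity in this order gives the last assertion. $\square$

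*Completion of the proof.* We start from the identity
$$\sum_{n\le x}\varrho(n)\Delta(n)^t\log n=\sum_{n\le x}\varrho(n)\sum_{\substack{p^j\le x/n\\ p\nmid n}}\varrho(p^j)\Delta(np^j)^t\log p^j.\tag{9.3}$$
Since $\Delta(np^j)\le(j+1)\Delta(n)$, the inner sum is always $\ll\Delta(n)^tx/n$. By Proposition 9.2, the integers with $n\in\mathcal R$ or $n>x/(\log x)^2$ contribute $o(x\mathcal S(x))$.

For any other $n$, we have $\Delta(np)=\Delta(n)$ whenever $p\nmid n$ and $\varepsilon x<np\le x$. Otherwise there would be divisors $d,d'$ of $n$ with $|\log(pd'/d)|<1$. Then $nd/d'$ would be a divisor of $n^2$ in $[\varepsilon x/e,\,ex]$, which is excluded.

The terms with $j\ge2$ are $\ll\Delta(n)^t(x/n)^{2/3}$ in total, and $\sum_{p\mid n}\log p\le\log x=o(x/n)$. By (1.1), the inner sum is therefore
$$\{z+O(\varepsilon)+o(1)\}\,\Delta(n)^tx/n.$$
As $\varepsilon$ is arbitrary, (9.3) is asymptotic to $zx\mathcal S(x)$. Partial summation gives Theorem 1.1(i), with $C_{t,\varrho}=zC'$. $\square$
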